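# Quantum cohomology is invariant under crepant resolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the big quantum cohomology of a projective Gorenstein orbifold and that of any projective crepant resolution are related by analytic continuation, as predicted by Ruan. There is no hypothesis on the dimension, on the isotropy groups, or on convergence. The same holds for any two projective crepant resolutions of a projective variety. We deduce the cohomological crepant resolution conjecture for all projective hard Lefschetz orbifolds, and the hyperkähler resolution conjecture for all projective symplectic resolutions of orbifolds.

## 1. Introduction

Let $\mathcal X$ be a Gorenstein orbifold and $Y$ a crepant resolution of its coarse space. Ruan [Ru] conjectured that the Chen–Ruan ring of $\mathcal X$ is obtained from the quantum cohomology of $Y$ by analytic continuation in the parameters of the exceptional curves. If $Y$ is holomorphic symplectic, his hyperkähler resolution conjecture predicts $H^*_{\rm CR}(\mathcal X;\mathbb C)\cong H^*(Y;\mathbb C)$. The conjecture was extended to the whole genus-zero theory in [BG], [CIT] and [CR].

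Previous results concern particular geometries.

* The genus-zero conjecture holds for toric wall-crossings and certain complete intersections in them [CIJ]. It holds for surface singularities of types A and D [CCIT1, Hu, BM], symmetric products of $\mathbb C^2$ [BG], and some quotients of $\mathbb C^3$ [BGh].
* Its analogue holds for threefold flops [LR] and ordinary flops [LLQW]. McLean [Mc] compared the small quantum products of birational Calabi–Yau manifolds over Novikov rings.
* The cohomological conjecture holds for Hilbert–Chow morphisms [LS, FG, LQ], generalized Kummer varieties [FTV], linear symplectic quotients [GK], transversal $A_1$ singularities [Pe], and, equivariantly, all ADE surface singularities [LP].
* Perroni and Rahm [PR] proved the ring isomorphism for the complexified Bianchi orbifolds, which are non-compact threefolds with isotropy in $SO(3)$.

To my knowledge no general result was known, even in dimension three. The convergence needed to state the conjecture is a hypothesis in [CR].

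### Notation

An *orbifold* is a smooth, proper, connected Deligne–Mumford stack over $\mathbb C$, with projective coarse space and trivial generic stabilizer. We write $H_Z$ for the Chen–Ruan cohomology of $Z$, $(\ ,\ )$ for its pairing, and $\deg$ for **half** the usual degree. Coordinates on odd cohomology anticommute, and we suppress Koszul signs. The genus-zero invariants [AGV] define an operator $M_Z$ by
$$(M_Z(\tau;Q)\alpha,\gamma)=(\alpha,\gamma)+\sum_{\beta,n}\frac{Q^\beta}{n!}\Big\langle\alpha,\tau,\dots,\tau,\frac{\gamma}{z-\psi}\Big\rangle_{0,n+2,\beta}.$$
It determines the big quantum product through $z\partial_\alpha M_Z=M_Z\circ(\alpha\star_\tau)$. Up to the sign of $z$, Givental's cone is the union of the spaces $zM_Z(\tau)H_Z[z]$.

Fix a normal projective variety $X$ with $K_X$ Cartier, and an integral ample class $\omega$ on $X$. A *crepant model* of $X$ is an orbifold $Z$ with a birational morphism $f:Z\to X$ such that $K_Z=f^*K_X$. Its twisted sectors have positive integral ages.

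Write $\theta\in H_Z$ as $\theta^0+\theta'+\theta^{\rm tw}+\theta^{\rm rest}$. Here $\theta^0$ has degree $0$, and $\theta'\in H^2(Z)$ and $\theta^{\rm tw}$ are the untwisted and twisted parts of degree $1$. With a formal variable $y$, put
$$\mathsf M_Z(\theta)=e^{\theta'/z}M_Z\big(\theta-\theta';\ Q^\beta=y^{\omega\cdot\beta}e^{\theta'\cdot\beta}\big).$$
The effective classes with $\omega\cdot\beta=d$ have finitely many images in $H_2(X;\mathbb Q)$. By the dimension constraint, the coefficient of $y^d$ in $e^{-(\theta^0+\theta')/z}\mathsf M_Z$ is therefore a polynomial in $z^{-1}$ and $\theta^{\rm rest}$. Its coefficients are formal series in $\theta^{\rm tw}$ and the $e^{\theta'\cdot\beta}$. We call them *basic series*. To continue $\mathsf M_Z$ analytically means to continue every basic series.

### Results

**Theorem 1.** *Let $Y$ and $\mathcal X$ be crepant models of $X$, with $Y$ a variety.*

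1. *Every basic series of $Y$ or $\mathcal X$ converges when $\theta^{\rm tw}$ is small and $-\mathrm{Re}\,\theta'$ is sufficiently positive on curves. It then also converges on the translates of this region by $H^2(X;\mathbb C)$.*
2. *There are paths $\theta_Y(r)$ and $\theta_{\mathcal X}(r)$, for $0<r<\infty$, along which $\mathsf M_Y$ and $\mathsf M_{\mathcal X}$ continue analytically. They leave the regions of convergence from $r=\infty$ and $r=0$ respectively.*
3. *There is a constant $\mathbb C[z^{\pm1}]$-linear isomorphism $\mathbb U:H_{\mathcal X}[z^{\pm1}]\to H_Y[z^{\pm1}]$ such that, for every $r$ and for $\sigma$ near $\theta_{\mathcal X}(r)$,*
$$\mathbb U\,\mathsf M_{\mathcal X}(\sigma)=\mathsf M_Y(\Upsilon(\sigma))\,\mathsf R(\sigma).\tag{1}$$
*Here $\Upsilon$ and $\mathsf R$ are power series in $y$ whose coefficients are holomorphic germs. The matrices $\mathsf R^{\pm1}$ are polynomial in $z$, and $\Upsilon(\theta_{\mathcal X}(r))=\theta_Y(r)$ at $y=0$. The differential $d\Upsilon$ is an isomorphism of big quantum cohomology rings.*
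4. *The map $\mathbb U$ preserves degree, where $\deg z=1$. It is $H^*(X)$-linear and satisfies $(\mathbb U(-z)\alpha,\mathbb U(z)\gamma)=(\alpha,\gamma)$ and $\mathbb U(1)=1+O(z^{-1})$.*

Thus $\mathbb U$ identifies the continued Givental cones. The crepant resolution conjecture is the case in which $X$ is the coarse space of $\mathcal X$. Taking $\mathcal X$ to be a variety covers all flops between smooth projective varieties.

For $y=0$ and $\theta\in H^2(Y)$, the product $\star_\theta$ is Ruan's quantum corrected product.

**Corollary 2.** *Let $X$ be the coarse space of $\mathcal X$. The quantum corrected product converges near the large radius limit and continues along a path $\theta(r)$ in $H^2(Y;\mathbb C)$. There are graded linear isomorphisms $\phi_r:H_{\mathcal X}\to H_Y$ with*
$$\lim_{r\to0}\phi_r^{-1}(\phi_r\alpha\star_{\theta(r)}\phi_r\gamma)=\alpha\cup_{\rm CR}\gamma .$$

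**Corollary 3.** *Suppose that $\omega$ satisfies the hard Lefschetz theorem on $H_{\mathcal X}$. Then there are a graded $H^*(X)$-linear isometry $\mathsf L:H_{\mathcal X}\to H_Y$ and a class $c\in H^2(Y;\mathbb C)$ such that, after analytic continuation,*
$$\mathsf L(\alpha\star_\sigma\gamma)=\mathsf L\alpha\star_{c+\mathsf L\sigma}\mathsf L\gamma .$$
*If $X$ is the coarse space of $\mathcal X$, this holds near $\sigma=0$. In particular, the Chen–Ruan ring is isomorphic to the quantum corrected ring of $Y$ at $c$.*

For the coarse space, the hypothesis says that $\mathrm{age}(g)=\mathrm{age}(g^{-1})$ for all isotropy elements $g$. This includes all orbifolds with isotropy in $SO(3)$. The hypothesis also holds when $\mathcal X\to X$ is a semismall resolution [dCM].

**Corollary 4 (hyperkähler resolution conjecture).** *Let $Y$ be a projective crepant resolution of the coarse space of a Gorenstein orbifold $\mathcal X$. If $Y$ is holomorphic symplectic, then $H^*_{\rm CR}(\mathcal X;\mathbb C)\cong H^*(Y;\mathbb C)$ as graded Frobenius algebras.*

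**What is not proved.** The formulation in [CR] also asks that $\mathbb U(H_{\mathcal X}[z])$ be complementary to $z^{-1}H_Y[z^{-1}]$. We obtain this only in the hard Lefschetz case, which is why Corollary 2 uses a moving frame. We do not show that the $e^{c\cdot\beta}$ are roots of unity, or relate $\mathbb U$ to $K$-theory, or treat higher genus. Radii of convergence may depend on the power of $y$.

### Method

We realize $Y$ and $\mathcal X$ as the two extremal fixed divisors of a $\mathbb C^*$-orbifold $W$ over $X$ with generic fibre $\mathbb P^1$. Localization splits off their quantum cohomologies as factors of the equivariant quantum cohomology of $W$. This step follows Iritani [I2].

The main new observation is that the two factors are **Galois conjugate**. By crepancy they are local rings. Their residue characters are the two roots of $\zeta(\zeta-\lambda)=Q_0$, the quantum relation of the generic fibre. The use of spectral factors in birational geometry is inspired by [KKPY].

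We then choose the bulk parameter of $W$ so that these factors extend over $\lambda=\infty$. Field patching turns them into an algebraic connection on a rational curve, with $Y$ at one end and $\mathcal X$ at the other. Convergence and continuation follow from this algebraicity.

## 2. The master space

Put $Y_+=Y$, $Y_-=\mathcal X$, $H_\pm=H_{Y_\pm}$ and $T=\mathbb C^*$. Cohomology has rational coefficients until §6.2. We write $IZ$ for the inertia stack of $Z$.

**Lemma 5.** *There are an orbifold $W$ with a $T$-action and an invariant morphism $W\to X$ with the following properties.*

* (a) *Over a dense open set $U\subset X$ we have $Y_\pm|_U=U$ and $W|_U=U\times\mathbb P^1$, with the standard action.*
* (b) *The closures of $U\times0$ and $U\times\infty$ are fixed components $\iota_\pm:Y_\pm\to W$. Their normal bundles $N_\pm$ have weight $\pm1$. They are pulled back from line bundles on the coarse spaces that are ample relative to $X$.*
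* (c) *Each restriction map $H^*(IW)\to H^*(IY_\pm)$ is surjective.*

*Proof.* The coarse space of $Y_\pm$ is the blowup of $X$ in an ideal $I_\pm$. Multiply these ideals by a suitable invertible ideal. We may then assume that they have the same zero set, and that $Y_\pm\to X$ are isomorphisms over its complement $U$.

Let $N_\pm$ be the pullback to $Y_\pm$ of $\mathcal O(1)=I_\pm\mathcal O$. Let $V_\pm$ be its total space, with fibre weight $\pm1$. The map $N_\pm\to\mathcal O$ gives a morphism $V_\pm\to X\times\mathbb A^1$. It is an isomorphism over $U$ and sends everything else into $X\times0$. Glue $V_+$ and $V_-$ along $U\times\mathbb C^*$ by inverting the coordinate. The result $W^\circ$ is smooth, and is separated over $X\times\mathbb P^1$. Its coarse space is open in the blowup of $X\times\mathbb P^1$ along $V(I_+)\times0\sqcup V(I_-)\times\infty$. It therefore has a $T$-linearized ample line bundle.

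We compactify as in [Kr, §5], keeping track of $T$. The frame bundle $P$ of $W^\circ$ is a smooth variety, affine over the coarse space, and $W^\circ=[P/GL]$. A large invariant linear system in a high power of the ample bundle embeds $P$ equivariantly in a projective space, with all points of $P$ stable for $GL$. Resolve the closure equivariantly. Then apply Kirwan's blowups [Ki] until every semistable point is stable. With suitable linearizations these operations preserve $P$ and its stability. They are $T$-equivariant because $T$ is connected and commutes with $GL$.

The quotient stack of the stable locus is an orbifold containing $W^\circ$. Resolve its rational map to $X$ by equivariant blowups outside $W^\circ$, and call the result $W$. Property (a) holds because $U\times\mathbb P^1$ is already proper over $U$, and (b) holds by construction.

For (c), note that $IV_\pm$ is open in the smooth proper stack $IW$. The image of restriction is the lowest-weight part of $H^*(IV_\pm)$ [De]. This group equals $H^*(IY_\pm)$, which is pure. ∎

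## 3. Localization

Let $\lambda$ be the equivariant parameter, and put
$$\lambda_\pm=\pm\lambda,\qquad w=1/\lambda,\qquad \nu_\pm=c_1(N_\pm),\qquad x_\pm=\lambda_\pm+\nu_\pm .$$
From now on $H_W$ and $M_W$ are equivariant. The module $H_W$ is free over $\mathbb Q[\lambda]$ and its pairing is perfect. The quantum structure constants of $W$ lie in $\mathbb Q[\lambda][[Q,\tau]]$. The coefficients of $M_W$ are rational in $\lambda$ and $z$, and we expand them at $z=0$.

Let $\dagger$ denote the adjoint combined with $z\mapsto-z$. For an untwisted class $\xi$ of degree $1$, we have the standard identities
$$z\partial_\alpha M=M\circ(\alpha\star),\qquad (z\,\xi Q\partial_Q+\xi)M=M\circ(\xi\star),\qquad M^\dagger M=1.\tag{2}$$
Moreover $M$ is homogeneous of degree $0$ when $z,\lambda,\tau$ have degree $1$ and $Q^\beta$ has degree $c_1\cdot\beta$.

Stirling's series
$$G(x)=\sqrt x\,\exp\Big(\frac{x\log x-x}{z}+\sum_{m\ge1}\frac{B_{2m}}{2m(2m-1)}\Big(\frac zx\Big)^{2m-1}\Big)$$
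satisfies $G(x)=xG(x-z)$. Define
$$\Delta_\pm=\lambda_\pm^{-\nu_\pm/z}\,G(x_\pm)/G(\lambda_\pm)\in H^*(Y_\pm)[w]((z)).$$
Then $\Delta_\pm^\dagger\Delta_\pm=x_\pm/\lambda_\pm$.

**Proposition 6.** *There are homogeneous series $\tau_\pm\in H_\pm[\lambda^{\pm1}][[Q,\tau]]$ of degree $1$, and linear maps $R_\pm:H_W\to H_\pm[\lambda^{\pm1}][[z,Q,\tau]]$, such that*
$$\iota_\pm^*M_W(\tau)=\Delta_\pm\,M_{Y_\pm}\big(\tau_\pm;\,Q^\beta\lambda_\pm^{-\nu_\pm\cdot\beta}\big)\,R_\pm .\tag{3}$$
*At $Q=0$ we have $\tau_\pm=\tau_\pm^\circ+\iota_\pm^*\tau$. The class $\tau^\circ_\pm$ is a linear combination of the $\nu_\pm^jw^{j-1}$ with $j\ge2$.*

*Proof.* This is the argument of [Br] and [I2]. See [CCIT2] for the treatment of stacky nodes.

Apply virtual localization [GP] to $\iota_\pm^*J$, where $J=zM_W1$. The marking carrying $1/(z-\psi)$ maps to $Y_\pm$. Say that a fixed stable map has *type I* if the component containing this marking is not mapped into $Y_\pm$. Then $\psi$ has nonzero weight, so the contribution is a power series in $z$. Let $\mathbf t(z)$ be $\iota^*_\pm\tau$ plus all contributions of type I.

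Any other fixed map is a connected curve in $Y_\pm$, carrying that marking, with maps of type I attached at nodes. These nodes have nonzero smoothing weights, so they persist along the fixed locus. Each contributes a type I term with $z$ replaced by $-\psi$. Hence, for dual bases $\phi_i,\phi^i$ of $H_\pm$,
$$\iota_\pm^*J=z+\mathbf t(z)+\sum\frac{Q^\beta}{n!}\Big\langle\mathbf t(-\psi),\dots,\mathbf t(-\psi),\frac{\phi_i}{z-\psi}\Big\rangle^{N_\pm}_{0,n+1,\beta}x_\pm\phi^i .$$
These invariants are twisted by the inverse equivariant Euler class of $N_\pm$. So $\iota_\pm^*J$ lies on the twisted Givental cone.

Isotropy acts trivially on $N_\pm$, so its index bundle has rank $1+\nu_\pm\cdot\beta$. Replacing the Euler class $\lambda_\pm+\nu_\pm$ by $1+\nu_\pm/\lambda_\pm$ thus rescales $Q^\beta$ as in (3). The quantum Riemann–Roch theorem [CG, Ts] says that the resulting twisted cone is $\Delta_\pm$ times the untwisted cone. Every point of the untwisted cone has the form $zM(\tau_\pm)v$, with $v$ a power series in $z$ [Gi; CCIT1, Appendix B]. Therefore
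$$\iota_\pm^*M_W1=\Delta_\pm M_{Y_\pm}(\tau_\pm)v.$$
By homogeneity all coefficients are Laurent polynomials in $\lambda$. Applying $z\partial_\alpha$ gives (3), with $R_\pm\alpha=z\partial_\alpha v+(\partial_\alpha\tau_\pm)\star v$.

At $Q=0$ we have $\iota_\pm^*M_W(\tau)=M_{Y_\pm}(\iota^*_\pm\tau)\iota^*_\pm$. Adding an untwisted class $a$ to the parameter then multiplies $M_{Y_\pm}$ by $e^{a/z}$. So $\tau_\pm^\circ/z$ is the polar part of $-\log\Delta_\pm$, which has the stated form. ∎

Consider the orthogonal idempotents $\Pi_\pm=M_W^{-1}(\iota_{\pm*}x_\pm^{-1}\iota_\pm^*)M_W$. By (2) and (3),
$$\Pi_\pm=\lambda_\pm^{-1}R_\pm^\dagger R_\pm,\qquad R_\pm R_\pm^\dagger=\lambda_\pm .\tag{4}$$
So $\Pi_\pm$ is a power series in $z$. Also $R_\pm=R_\pm\Pi_\pm$, and $R_\pm$ maps the image of $\Pi_\pm$ isomorphically onto $H_\pm$ with scalars extended. Differentiation gives
$$z\partial_\alpha\Pi_\pm=[\Pi_\pm,\alpha\star],\qquad R_\pm\circ(\alpha\star)=(\partial_\alpha\tau_\pm)\star R_\pm+z\partial_\alpha R_\pm .\tag{5}$$
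Set $z=0$. The first equation shows that $\Pi_\pm$ becomes quantum multiplication by an idempotent $e_\pm$. The second shows that $\varphi_\pm(\alpha)=\partial_\alpha\tau_\pm$ is a ring homomorphism. It identifies the factor cut out by $e_\pm$ with $(H_\pm,\star_{\tau_\pm})$.

All of this applies when $X$ is a point and $W=\mathbb P^1$. We mark the resulting objects with a superscript $\mathbb P^1$. Let $\rho:H_W\to H_{\mathbb P^1}$ and $\epsilon:H_\pm\to\mathbb Q$ be the restrictions to the fibres over a point of $U$. They vanish on twisted sectors, and $\epsilon$ is the projection to degree $0$.

**Lemma 7.** *Discard all terms with $\omega\cdot\beta>0$. Then $\epsilon$ is a ring homomorphism with nilpotent kernel, and $\rho$ is a ring homomorphism to $(H_{\mathbb P^1},\star_{\rho\tau})$. Moreover*
$$\epsilon\tau_\pm=\tau_\pm^{\mathbb P^1}(\rho\tau),\qquad \epsilon R_\pm=R_\pm^{\mathbb P^1}(\rho\tau)\,\rho .$$

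*Proof.* The remaining curves are contracted in $X$. On $Y_\pm$ they satisfy $c_1\cdot\beta=0$, by crepancy. So, modulo the nilpotent odd variables, a product of classes of degrees $i$ and $j$ has degree at least $i+j$. This shows that $\ker\epsilon$ is nilpotent.

The moduli spaces of contracted curves map to $X$. Over $U$ they are products of $U$ with the moduli spaces for the fibre. Hence
$$\rho M_W(\tau)=M_{\mathbb P^1}(\rho\tau)\rho,\qquad \epsilon M_{Y_\pm}(\tau_\pm)=e^{\epsilon\tau_\pm/z}\epsilon .$$
By (2), both restrictions are ring homomorphisms. Applying $\epsilon$ to (3) gives
$$e^{\tau_\pm^{\mathbb P^1}/z}R_\pm^{\mathbb P^1}\rho=e^{\epsilon\tau_\pm/z}\epsilon R_\pm.$$
Evaluate on $1$, take logarithms, and compare polar parts. This gives the first identity, and the second follows. ∎

## 4. The two ends are Galois conjugate

Choose a basis $\xi_i$ of the non-equivariant group $H^2(W)$ and an ample class $h$, all integral on the coarse space. Take indeterminates $q_i$ and $t$. Put $\kappa=\mathbb Q(q_i)$ and $k=\kappa((t))$, and substitute
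$$Q^\beta=t^{h\cdot\beta}y^{\omega\cdot\beta}\prod_i q_i^{\xi_i\cdot\beta}.$$
Let $Q_0\in t\kappa[t]$ be the monomial of the generic fibre $\mathbb P^1$. Consider the rings
$$A_{\rm in}=\kappa[\lambda][[t]],\qquad A_{\rm out}=\kappa[w][[t]],\qquad A_0=\kappa[\lambda^{\pm1}][[t]].$$
Let $K_{\rm in},K_{\rm out},K_0$ be their fraction fields, and put $K=k(\lambda)$. Note that $K_{\rm out}\subset k((w))$.

Let $s=\sum s_j\phi_j$ be a formal point of $H_-$. For a field $F$, write $\widehat F=F[[z,y,s]]$. Tensor products with $H_W$ are taken over $\mathbb Q[\lambda]$.

**Lemma 8.** *There is $\tau\in H_W\otimes A_{\rm in}[[y,s]]$, vanishing at $t=s=0$, such that $\tau_+$ has no positive powers of $\lambda$ and $\tau_-=s+O(w)$. It satisfies $\rho\tau=0$ at $y=s=0$.*

*Proof.* For a pair of Laurent polynomials in $\lambda$, let $\mathrm{pr}$ retain the positive powers of the first and the nonnegative powers of the second. Consider the linear map
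$$\Lambda=\mathrm{pr}\circ(\iota_+^*,\iota_-^*):H_W\to\lambda H_+[\lambda]\oplus H_-[\lambda].$$
It is surjective. Indeed, $\iota_-^*$ is surjective by Lemma 5(c), while $\iota_{+*}\alpha$ restricts to $((\lambda+\nu_+)\alpha,0)$. Choose a parity-preserving $\mathbb Q$-linear section $\varsigma$ of $\Lambda$.

By Proposition 6, $\mathrm{pr}(\tau_+,\tau_-)=\Lambda\tau+t\,\Xi(\tau)$, where $\Xi$ does not increase $t$-adic distances. The contraction
$$\tau\mapsto\varsigma\big((0,s)-t\,\Xi(\tau)\big)$$
has a fixed point. At this point $\mathrm{pr}(\tau_+,\tau_-)=(0,s)$, as required.

By Lemma 7, at $y=s=0$ the class $\rho\tau$ solves the same equation for $\mathbb P^1$. There $\Lambda$ is bijective, so the solution is unique. Zero is a solution, because by homogeneity $\tau^{\mathbb P^1}_\pm(0)$ involves only the monomials $Q_0^d\lambda^{1-2d}$ with $d\ge1$. ∎

Fix this $\tau$. Put
$$\delta=\sqrt{\lambda^2+4Q_0}=\lambda+2Q_0w+\cdots\in K_{\rm out}.$$
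The roots of $\lambda^2+4Q_0$ are simple and have positive $t$-adic valuation. Taylor expansion at one of them shows that $\delta\notin K_{\rm in}$. We obtain quadratic extensions
$$L_{\rm in}=K_{\rm in}(\delta),\qquad L=K(\delta)=k(u),\qquad\text{where } u=\tfrac12(\lambda+\delta),\quad \lambda=u-Q_0/u .$$

**Proposition 9.** *The operators $\Pi_+$ and $\Pi_-$ are defined over $\widehat L_{\rm in}$. The involution $\delta\mapsto-\delta$ exchanges them.*

*Proof.* We work at $\tau+\tau'$, where $\tau'$ is a general formal point of $H_W$, and set $\tau'=0$ at the end.

First let $y=s=\tau'=0$. The quantum algebra $\mathcal A$ of $W$ is defined over $K_{\rm in}$. By Lemmas 7 and 8, $\rho$ maps it to the algebra of $\mathbb P^1$, which is
$$K_{\rm in}[\zeta]/(\zeta(\zeta-\lambda)-Q_0).$$
Here $\zeta$ restricts to $\lambda$ at $0$ and to $0$ at $\infty$. Lemma 7 also gives $\epsilon\varphi_\pm=\varphi_\pm^{\mathbb P^1}\rho$. Reducing modulo $t$ shows that the character $\varphi^{\mathbb P^1}_\pm$ sends $\zeta$ to the root $(\lambda\pm\delta)/2$. So $\epsilon\varphi_+$ and $\epsilon\varphi_-$ are conjugate characters $\mathcal A\to L_{\rm in}$.

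The factor of $\mathcal A\otimes K_0$ cut out by $e_\pm$ is $(H_\pm\otimes K_0,\star)$, which is local by Lemma 7. So $e_\pm$ is the primitive idempotent belonging to the character $\epsilon\varphi_\pm$. It follows that $e_+$ and $e_-$ are defined over $L_{\rm in}$ and are conjugate. Idempotents lift uniquely along formal variables, so the same holds with $y,s,\tau'$ restored.

Now fix a sign, and write $\Pi=\sum_j\Pi_jz^j$, with $\Pi_0=e\star$. Equation (5) in the direction $e$, together with $\Pi^2=\Pi$, gives for $j\ge1$
$$[\Pi_j,\Pi_0]=\partial_e\Pi_{j-1},\qquad \Pi_j-\Pi_0\Pi_j-\Pi_j\Pi_0=\sum_{0<i<j}\Pi_i\Pi_{j-i}.$$
Here $\partial_e$ differentiates only in $\tau'$. The first equation determines the off-diagonal blocks of $\Pi_j$ relative to $\Pi_0$. The second determines the diagonal blocks. This recursion preserves the field of definition and commutes with conjugation. ∎

## 5. An algebraic connection

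### 5.1. The connections at the two ends

Let $a_\pm$ be $\epsilon\tau_\pm$ at $y=s=0$. Let $b_\pm$ be the untwisted degree-one part of $\tau_\pm$ at $w=y=s=0$. Both are divisible by $t$. Put
$$\vartheta_\pm=\tau_\pm-a_\pm-b_\pm,\qquad c_\pm^\beta=(\pm1)^{\nu_\pm\cdot\beta}\,t^{h\cdot\beta}e^{b_\pm\cdot\beta}\prod_i q_i^{\xi_i\cdot\beta}\in k^*,$$
$$S_\pm=M_{Y_\pm}\big(\vartheta_\pm;\ c_\pm^\beta\,w^{\nu_\pm\cdot\beta}y^{\omega\cdot\beta}\big).$$
By the string and divisor equations, (3) becomes
$$\iota_\pm^*M_W=\Delta_\pm\,e^{(a_\pm+b_\pm)/z}\,S_\pm R_\pm .\tag{6}$$

At $y=s=0$, the class $\vartheta_\pm$ has components only in degrees at least $1$. If also $w=0$, it has components only in degrees at least $2$. For $\vartheta_+$ this uses that $Y$ is a variety. Furthermore, $\nu_\pm+m\omega$ is ample for large $m$.

It follows that $S_\pm$ has entries in $K_{\rm out}[z^{-1}][[y,s]]$. Each coefficient of a monomial in $w,z^{-1},y,s$ is a **finite** sum of Gromov–Witten terms. So the series defining $S_\pm$ converges $w$-adically as well as $t$-adically, to the same limit.

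Introduce the symbols
$$\ell_\pm=\log c_\pm+\nu_\pm\log w,\qquad \theta_\pm=\ell_\pm+\vartheta_\pm .$$
Formally $\mathsf M_{Y_\pm}(\theta_\pm)=e^{\ell_\pm/z}S_\pm$. Until §6.2 we use only the derivatives of $\ell_\pm$ and the exponentials $e^{\ell_\pm\cdot\beta}$.

Let $\partial$ be one of $\partial_{s_j}$, $y\partial_y$, $\partial_\lambda$, or $\partial_i=q_i\partial_{q_i}$. On $H_\pm\otimes\widehat K_0[z^{-1}]$ define
$$\nabla_\partial=\partial+z^{-1}\,\partial(\theta_\pm+\omega\log y)\star .$$
At $y=s=0$ define also
$$\mathrm{Gr}=z\partial_z+\deg-z^{-1}\big((1-\deg)\vartheta_\pm\big)\star,$$
where $\deg$ acts on $H_\pm$ only. By (2) and homogeneity,
$$S_\pm\circ\nabla_\partial=\big(\partial+z^{-1}\partial(\ell_\pm+\omega\log y)\big)\circ S_\pm,\qquad S_\pm\circ\mathrm{Gr}=(z\partial_z+\deg)\circ S_\pm .\tag{7}$$

On $W$, the direction $\partial_\lambda$ is controlled by the shift operator of [BMO, I1]. We give its construction because $W$ is a stack.

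**Lemma 10.** *At $y=s=0$ there is an operator $\mathbb S$ on $H_W\otimes K_{\rm in}[[z]]$, semilinear for $\lambda\mapsto\lambda-z$, such that*
$$\iota^*_\pm M_W\circ\mathbb S=\mathcal E_\pm\,e^{-z\partial_\lambda}\circ\iota_\pm^*M_W,\qquad \mathcal E_+=x_+,\quad \mathcal E_-=\frac{Q_0}{x_-+z}.$$

*Proof.* Take a three-dimensional torus with equivariant parameters $\mu,\lambda,z$. Let it act on $W$ through $\mu$, and on $\mathbb C^2$ with weights $\lambda-\mu$ and $\lambda-z-\mu$. Let $E$ be the quotient of $W\times(\mathbb C^2\setminus0)$ by the first factor of the torus. This is a $W$-bundle over $\mathbb P^1$. Over $0$ we have $\mu=\lambda$, and the base has tangent weight $-z$. Over $\infty$ we have $\mu=\lambda-z$, and the base has tangent weight $z$.

Let $j_0,j_\infty$ be the inclusions of these two fibres, and let $\hat\tau$ be the pullback of $\tau$ to $E$. Let $\beta_\pm$ be the class of the section defined by a point of $Y_\pm$. Then $\beta_--\beta_+$ is the class of the generic fibre of $W\to X$. Define
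$$(\gamma,\mathbb S\alpha)=\sum\frac{Q^{\beta-\beta_+}}{n!}\big\langle j_{0*}\gamma,\hat\tau,\dots,\hat\tau,j_{\infty*}\alpha\big\rangle^E_{0,n+2,\beta},$$
summing over section classes with $\omega\cdot\beta=0$. These invariants are polynomials in $\lambda$ and $z$, and the powers of $t$ are bounded below. So $\mathbb S$ has the stated coefficients and semilinearity.

A fixed stable map consists of a possibly twisted section through a fixed component $F$ of $W$, with tails in the two special fibres. By localization on $W$, the tails sum to the restrictions to $F$ of $M_W(-z)\gamma$ and of $e^{-z\partial_\lambda}M_W\alpha$.

For $F=Y_\pm$, the sections are constant, with monodromies $g$ and $g^{-1}$ at the two ends. Integration over them gives the orbifold Poincaré pairing. The nontrivial $g$-eigenbundles of $TF$ have no cohomology on such a section. Neither has $N_+$, which has degree $-1$. The bundle $N_-$ has degree $1$, with sections of weights $x_-$ and $x_-+z$. So $Y_+$ and $Y_-$ contribute with the factors $1$ and $Q_0/(x_-(x_-+z))$.

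Now compare with $(\gamma,\mathbb S\alpha)=(M_W(-z)\gamma,M_W\mathbb S\alpha)$. In this pairing $Y_\pm$ contributes with the factor $1/x_\pm$. Since $\gamma$ is arbitrary, the formula follows. ∎

### 5.2. Patching

Embed $L$ and $L_{\rm in}$ in $K_0\times K_0$ by $\delta\mapsto(\delta,-\delta)$. They then act on $(H_+\oplus H_-)\otimes\widehat K_0$. The two resulting maps $L=k(u)\to k((w))$ are the expansions at $u=\infty$ and at $u=0$.

**Proposition 11.** *There is a free $\widehat L$-submodule $\mathcal M\subset(H_+\oplus H_-)\otimes\widehat K_{\rm out}$ whose bases project to bases of each $H_\pm\otimes\widehat K_{\rm out}$. Writing $\mathcal M_0$ for its reduction at $y=s=0$, we have:*

* (a) *$\mathcal M$ is stable under $z\nabla_{\partial_{s_j}}$ and $z\nabla_{y\partial_y}$.*
* (b) *$\mathcal M_0$ is stable under $H^*(X)$, $z\nabla_{\partial_i}$, $z\nabla_{\partial_\lambda}$ and $z\,\mathrm{Gr}$.*
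* (c) *For $m,m'\in\mathcal M_0$, the pairs $(\epsilon m_\pm)_\pm$ and $\big((m_\pm(-z),m'_\pm(z))\big)_\pm$ lie in $L[[z]]$.*

*Proof.* We first construct a module over $\widehat L_{\rm in}$ with the analogous properties, and then patch.

**The inner module.** Let $r_\pm$ be $\epsilon R_\pm(1)$ at $y=s=0$. It equals $R_\pm^{\mathbb P^1}(1)$ and is a unit of $K_0[[z]]$. Put
$$\mathcal R=(R_+/r_+,\ R_-/r_-),\qquad \mathcal M_{\rm in}=\mathcal R(H_W\otimes\widehat K_{\rm in}).$$
Choose a basis $m_j$ of the image of $\Pi_+$ over $\widehat L_{\rm in}$. By Proposition 9, the conjugates $\bar m_j$ form a basis of the image of $\Pi_-$. Hence the elements $\mathcal R(m_j+\bar m_j)$ form an $\widehat L_{\rm in}$-basis of $\mathcal M_{\rm in}$. By (4), this basis projects to a basis of each $H_\pm\otimes\widehat K_0$.

**Property (a).** By (2), (6) and (7), $\mathcal R$ intertwines the quantum connection of $W$ in the directions $s$ and $y$ with $\nabla$. The connection of $W$ is defined over $\widehat K_{\rm in}$, so (a) holds for $\mathcal M_{\rm in}$.

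**Property (c).** Set $y=s=0$. For $W=\mathbb P^1$, the inner module has rank one and contains $\mathcal R1=(1,1)$. It therefore equals $L_{\rm in}[[z]]$. Lemma 7 now gives the assertion about $\epsilon$ for general $W$.

By (4),
$$(\alpha(-z),\Pi_\pm\gamma)=\frac{r_\pm(-z)r_\pm(z)}{\lambda_\pm}\,\big((\mathcal R\alpha)_\pm(-z),(\mathcal R\gamma)_\pm\big).$$
The two left sides form an element of $L_{\rm in}[[z]]$, by Proposition 9. The case $W=\mathbb P^1$, $\alpha=\gamma=1$ shows that the two scalar factors form a unit of $L_{\rm in}[[z]]$. This proves the assertion about the pairing.

**Property (b).** Keep $y=s=0$. Classes from $X$ commute with $M_W$, $\Delta_\pm$ and $S_\pm$, because all curves are contracted in $X$. Hence they commute with $\mathcal R$.

The following operators preserve $H_W\otimes K_{\rm in}[[z]]$:
$$z\partial_i+(\xi_i+\partial_i\tau)\star,\qquad z(z\partial_z+\mathrm{Deg})-\big(c_1^T(W)+(1-\mathrm{Deg})\tau\big)\star .$$
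Here $\xi_i$ is lifted equivariantly, and $\mathrm{Deg}$ is the grading operator of $H_W$, including $\lambda\partial_\lambda$. The map $M_W$ intertwines these operators with $z\partial_i+\xi_i$ and $z(z\partial_z+\mathrm{Deg})-c_1^T(W)$.

We have $\iota_\pm^*c_1^T(W)=x_\pm-K_X$, and $\Delta_\pm$ is homogeneous of degree $0$. By (6) and (7), each of the two operators $\mathcal D^W$ therefore satisfies $\mathcal R\mathcal D^W=(\mathcal D+\eta)\mathcal R$. Here $\eta\in K_0[[z]]^2$ is a pair of scalars, and, respectively,
$$\mathcal D=z\nabla_{\partial_i},\qquad \mathcal D=z\,\mathrm{Gr}+\lambda z\nabla_{\partial_\lambda}+K_X .$$
Since $\epsilon\mathcal R1=(1,1)$ is constant and $\epsilon\vartheta_\pm=0$, we have $\epsilon\mathcal D\mathcal R1=0$. Thus $\eta=\epsilon\mathcal R\mathcal D^W1$, which lies in $L_{\rm in}[[z]]$ by (c). Both operators $\mathcal D$ therefore preserve the inner module.

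It remains to treat $z\nabla_{\partial_\lambda}$. It is nilpotent modulo $z$, so its exponential converges $z$-adically. Lemma 10, equations (6) and (7), and the identity $G(x)=xG(x-z)$ give
$$\mathcal R\,\mathbb S=\eta\,\exp(-z\nabla_{\partial_\lambda})\,\mathcal R .$$
Here $\eta_\pm$ is the unit
$$e^{(a_\pm(\lambda-z)-a_\pm(\lambda))/z}\;r_\pm(\lambda-z)/r_\pm(\lambda),$$
multiplied by $\lambda$ for the sign $+$ and by $Q_0/(z-\lambda)$ for the sign $-$. As before, $\eta=\epsilon\mathcal R\mathbb S1\in L_{\rm in}[[z]]$. So $\exp(-z\nabla_{\partial_\lambda})$ preserves the inner module. That module is $z$-adically closed, so the logarithm $-z\nabla_{\partial_\lambda}$ preserves it too. This completes (b).

**Patching.** We use three facts from Harbater–Hartmann [HH, §4], applied to $\mathbb P^1$ over $\kappa[[t]]$:
$$K_{\rm in}\cap K_{\rm out}=K,\qquad GL_n(K_0)=GL_n(K_{\rm out})\,GL_n(K_{\rm in}),\qquad K_0=K\cdot A_0 .$$
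The third gives $K_0=K_{\rm in}+K_{\rm out}$. Hence the matrix factorization extends, order by order, to $\widehat K_0$.

Factor the matrix of a $\widehat K_{\rm in}$-basis of $\mathcal M_{\rm in}$. We obtain a common basis of $\mathcal M_{\rm in}$ and $\mathcal M_{\rm out}=(H_+\oplus H_-)\otimes\widehat K_{\rm out}$. Its $\widehat K$-span is
$$\mathcal M=\mathcal M_{\rm in}\cap\mathcal M_{\rm out},$$
and the same description holds after setting $y=s=0$.

The operators in (a) and (b), and the operator $(\delta,-\delta)$, preserve both modules. Hence they preserve the intersection. The pairs in (c) lie in $L_{\rm in}[[z]]\cap K_{\rm out}[[z]]^2=L[[z]]$. Finally, $\widehat L$ is local and finite étale over $\widehat K$, so $\mathcal M$ is free over $\widehat L$. The assertion about bases follows from $\mathcal M\otimes_{\widehat K}\widehat K_{\rm out}=\mathcal M_{\rm out}$. ∎

## 6. Proof of Theorem 1

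### 6.1. Reduction to one differential equation

Let $n$ be the rank of $\mathcal M$. Let $\Theta_\pm$ be the matrices of the two projections of a basis. They are invertible over $k((w))[[z,y,s]]$. In a formula with the sign $\pm$, elements of $L$ are expanded at the corresponding end.

**Lemma 12.** *There are invertible matrices $\Phi_\pm$ over $k((w))$, a matrix $A$ over $L$, and an invertible matrix $B$ over $L((z))[[y,s]]$, such that*
$$S_\pm\Theta_\pm=z^{-\lfloor\deg\rfloor}\Phi_\pm B,\qquad w\partial_w\Phi_\pm+\nu_\pm\Phi_\pm=\Phi_\pm A.\tag{8}$$
*The matrices $A$ and $B$ do not depend on the sign.*

*Proof.* Let $\mathcal V$ be the kernel of the $L$-linear operator $\mathrm{Gr}(\mathrm{Gr}-\frac12)$ on $\mathcal M_0[z^{-1}]=L((z))^n$. On $k((w))((z))^n$, by (7), the kernel is
$$S_\pm^{-1}z^{-\lfloor\deg\rfloor}\big(H_\pm\otimes k((w))\big),$$
of dimension $n$. Expand its elements in an $L$-basis of $k((w))$. Each component is again in the kernel, so the kernel is spanned by $\mathcal V$. Thus $\dim_L\mathcal V=n$ and $\mathcal M_0[z^{-1}]=\mathcal V((z))$.

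Choose a basis of $\mathcal V$ consisting of eigenvectors of $\mathrm{Gr}$. Write its image under $S_\pm|_{y=s=0}$ as $z^{-\lfloor\deg\rfloor}\Phi_\pm$. The operator $\nabla_{w\partial_w}$ commutes with $\mathrm{Gr}$, so it preserves both eigenspaces in $\mathcal V$. Let $A$ be its matrix. Then (7) gives the differential equation in (8).

Define $B_\pm$ by the first equation in (8). At $y=s=0$, both equal the change-of-basis matrix between the chosen bases of $\mathcal M_0$ and $\mathcal V$. By (7) and Proposition 11, both satisfy the same equations
$$z\partial_{s_j}B=BC_j,\qquad zy\partial_yB+\tilde\omega B=BC_y,$$
with coefficients defined over $L$. Here $\tilde\omega$ is the matrix of $\omega$ in the basis of $\mathcal V$. Both $\tilde\omega$ and $C_y|_{y=s=0}$ are nilpotent. So these equations determine $B_\pm$ recursively from its initial value, by operations over $L((z))$. Hence $B_+$ and $B_-$ are expansions of one matrix $B$. ∎

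Let $\bar\theta_\pm$ be $\theta_\pm$ at $y=s=0$, and let $\bar\theta^1_\pm$ be its part of degree one. Let $\mathcal P_\pm\subset k((w))$ be the field generated over $L$ by the entries of $\Phi_\pm$.

**Lemma 13.**

* (a) *The matrix $\partial\vartheta_\pm/\partial s$ is invertible at $y=s=0$.*
* (b) *The vectors $\partial_i\bar\theta^1_\pm$ span the degree-one part of $H_\pm\otimes k((w))$.*
* (c) *All coefficients of $S_\pm$, $\Theta_\pm$ and $\vartheta_\pm$ lie in $\mathcal P_\pm$. So does $f(\bar\theta^1_\pm)$, for every basic series $f$ of $Y_\pm$.*

*Proof.* (a) For the sign $-$, this follows from $\vartheta_-=s+O(w)$. On $\mathcal M_0/z\mathcal M_0$, the operators $z\nabla_{\partial_{s_j}}$ are $L$-linear. At either end they become $(\partial_{s_j}\vartheta_\pm)\star$. Their linear independence can be tested at either end, and $\dim H_+=\dim H_-=n$.

(b) For the sign $+$, we have $\partial_i\bar\theta_+^1=\xi_i|_Y+O(t)$. These vectors span by Lemma 5(c).

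To pass to the other end, filter $\mathcal M_0[z^{-1}]$ decreasingly by the eigenvalues of $\mathrm{Gr}$. This filtration is defined over $L$. At $y=s=0$, neither $S_\pm$ nor its inverse decreases total degree, where $\deg z=1$. So the induced filtration on $\mathcal M_0/z\mathcal M_0$ is the degree filtration of $H_\pm$, at both ends. Statement (b) says that the images of the maps $z\nabla_{\partial_i}:\mathrm{gr}^0\to\mathrm{gr}^1$ span $\mathrm{gr}^1$. This condition does not depend on the end.

(c) Let $\pi:k((w))\to\mathcal P_\pm$ be a $\mathcal P_\pm$-linear retraction, applied to coefficients. By (8), the product $S\Theta$ has coefficients in $\mathcal P_\pm$. Applying $\pi$ to $S^{-1}(S\Theta)=\Theta$ gives
$$\pi(S^{-1})\,S=\pi(\Theta)\,\Theta^{-1}.$$
The left side is $1+O(z^{-1})$ and the right side has no negative powers of $z$. So both equal $1$. This proves the claim for $S$ and $\Theta$. It follows for $\vartheta$, since $S1=1+\vartheta/z+O(z^{-2})$.

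By (a), we can replace $s$ by the coordinates $\eta=\vartheta-\vartheta|_{y=s=0}$. This change of variables is defined over $\mathcal P_\pm[[y]]$. So all Taylor coefficients of $S$ in $\eta$ and $y$ lie in $\mathcal P_\pm$. Each coefficient of $y^d$ is polynomial in the coordinates of degree at least $2$, so we may re-expand it about the origin in these coordinates. Multiplying by $e^{-\vartheta'/z}$, which is polynomial in $\vartheta'$, then gives the values $f(\bar\theta^1_\pm)$. ∎

### 6.2. Convergence

We now forget the $t$-adic topology. The field $k$ has characteristic zero and the cardinality of the continuum, so we can choose an abstract embedding $k\subset\mathbb C$. By the finiteness noted in §5.1, all our identities of series in $w$ remain valid.

To obtain convergence in several variables, we let this embedding vary. Choose a transcendence basis $p=(p_a)$ of $k$ over $\mathbb Q$, with complex value $p^0$. Every element of $k$ extends uniquely to a germ at $p^0$ of an algebraic function of finitely many $p_a$. The germ is holomorphic, because the coordinates of $p^0$ are algebraically independent. In each argument below only finitely many $p_a$ occur. Choose branches $\log c_\pm(p)\in H^2(Y_\pm;\mathbb C)$.

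**Every element of $\mathcal P_\pm$ is a power of $w$ times a holomorphic germ in $(w,p)$ at $(0,p^0)$.** To see this, truncate $\Phi_\pm$ at high order to a Laurent polynomial matrix $g$. Then $\Psi=\Phi_\pm g^{-1}=1+O(w)$, and
$$w\partial_w\Psi+\nu_\pm\Psi=\Psi A_1,$$
where $A_1$ has entries in $L$. This equation forces $A_1=\nu_\pm+O(w)$. So it is a system with a simple pole, constant nilpotent residue, and coefficients holomorphic in $(w,p)$. Its formal solution converges, locally uniformly in $p$. This proves the claim for the entries of $\Phi_\pm$. It extends to quotients, because the leading coefficient of a nonzero denominator lies in $k^*$ and so does not vanish at $p^0$.

We use the following theorem of Gabrielov [Ga] and Eakin–Harris [EH].

> Let $F:(\mathbb C^a,0)\to(\mathbb C^b,0)$ be an analytic germ of generic rank $b$. If $f$ is a formal power series and $f\circ F$ converges, then $f$ converges.

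Choose an integer $m$ such that $\nu_\pm+m\omega$ is ample. Choose a rational basis $D_j$ of $H^2(Y_\pm)$ consisting of integral classes that are positive on the closed cone of curves, and such that
$$\nu_\pm+m\omega=\sum n_jD_j,\qquad n_j\in\mathbb Q_{>0}.$$
Write $\theta'=\sum D_j\log v_j$. A basic series $f$ in the coefficient of $y^d$ is then a power series in the $v_j$ and $\theta^{\rm tw}$.

Substitute $\theta=\bar\theta_\pm^1+m\omega\log w$. For a suitable integer $N$, this defines an analytic germ
$$F:(w^{1/N},p)\longmapsto(v,\theta^{\rm tw})$$
which vanishes on $w=0$. On the coefficients of $\bar\theta^1_\pm$, each derivation $\partial_i$ acts as a $k$-linear combination of the $\partial/\partial p_a$. By Lemma 13(b), the Jacobian $\partial\bar\theta^1_\pm/\partial p$ therefore has a nonzero minor of size equal to the dimension of the target. This minor is a series over $k$, so it remains nonzero at $p=p^0$. In particular $F$ has full generic rank.

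The pullback $f\circ F=w^{md}f(\bar\theta_\pm^1)$ converges, by Lemma 13(c). Hence $f$ converges.

A translation by $H^2(X;\mathbb C)$ multiplies the terms of $f$ by only finitely many different constants, so it preserves absolute convergence. This proves part 1. It also shows that $\bar\theta_\pm$ lies in the domain of convergence of $f$ for small $w$.

### 6.3. Continuation

At $p=p^0$, equation (8) continues $\Phi_\pm$ along every path in the $u$-line that avoids a finite set. Hence the elements of $\mathcal P_\pm$ continue meromorphically, and so do their $p$-derivatives. Only countably many such functions occur in Lemmas 12 and 13.

Choose a ray from $u=0$ to $u=\infty$ that avoids:

* the poles of $A$, and the zeros of $\lambda$ and $d\lambda$;
* the zeros of the denominators of those countably many functions;
* the zeros of $\det\Theta_\pm|_{z=y=s=0}$, of $\det(\partial\vartheta_\pm/\partial s)|_{y=s=0}$, and of the Jacobian minors above.

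All but countably many rays qualify. Parametrize the ray by $r=|u|$. Let $\theta_Y(r)$ and $\theta_{\mathcal X}(r)$ be the continuations along it of $\bar\theta_+$ and $\bar\theta_-$, at $p=p^0$.

Let $f$ be a basic series. Solutions of linear differential equations depend holomorphically on parameters. So $f(\bar\theta^1_\pm)$ continues to a holomorphic function $\tilde f(u,p)$ near $\{\text{ray}\}\times\{p^0\}$. The map $\bar\theta^1_\pm(u,p)$ is a submersion there.

Near the starting end, $\tilde f$ is locally constant on the fibres of this submersion. By the identity principle, the same holds along the whole ray. Thus near each point of the ray, $\tilde f$ is the pullback of a unique holomorphic germ. These germs form an analytic continuation of $f$. This proves part 2.

### 6.4. The transformation $\mathbb U$

Set $p=p^0$. By (8), $e^{\ell_+}\Phi_+$ and $e^{\ell_-}\Phi_-$ are fundamental solutions of the same linear system along the ray. Hence $e^{\ell_+}\Phi_+=U_0\,e^{\ell_-}\Phi_-$ for a constant invertible matrix $U_0$. It preserves parity, because the system preserves the two eigenspaces in $\mathcal V$. Put
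$$\mathbb U=z^{-\lfloor\deg\rfloor}\,U_0\,z^{\lfloor\deg\rfloor}.$$
This map preserves degree. At each point of the ray, (8) gives the identity of formal series in $y$ and $s$
$$\mathsf M_Y(\theta_+)\,\Theta_+=\mathbb U\,\mathsf M_{\mathcal X}(\theta_-)\,\Theta_- .$$
By Lemma 13(a) we may use $\sigma=\theta_-$ as a coordinate in place of $s$. This gives (1) as a formal identity, with $\Upsilon=\theta_+$ and $\mathsf R=\Theta_+\Theta_-^{-1}$. The $z$-degrees of $\mathsf R^{\pm1}$ are bounded by those of $\mathbb U^{\pm1}$, so both are polynomial in $z$.

Equation (1) is the Birkhoff factorization of $\mathbb U\mathsf M_{\mathcal X}(\sigma)$. It exists at $y=0$ and $\sigma=\theta_{\mathcal X}(r)$. It therefore exists holomorphically for nearby $\sigma$, and extends order by order in $y$. By uniqueness it agrees with the formal factorization. So the coefficients of $\mathsf R$ and $\mathsf M_Y(\Upsilon)$ are holomorphic. The same is true of $\Upsilon$, which is the coefficient of $z^{-1}$ in $\mathsf M_Y(\Upsilon)1$.

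Differentiate (1) and set $z=0$. With $\mathsf R_0=\mathsf R|_{z=0}$, we get
$$\mathsf R_0(\alpha\star\gamma)=d\Upsilon(\alpha)\star\mathsf R_0\gamma.\tag{9}$$
So $d\Upsilon$ is an injective unital ring homomorphism between spaces of equal dimension. This proves part 3.

At $y=s=0$, the operator $e^{\ell_\pm/z}S_\pm$ preserves the pairing and $\epsilon$, and commutes with $H^*(X)$. By Proposition 11, in the basis of $\mathcal V$ these three structures are given by the same rational functions of $u$ at both ends. Hence $\mathbb U$ preserves them. Finally, $\epsilon\mathbb U=\epsilon$ and homogeneity give $\mathbb U(1)=1+O(z^{-1})$. This proves part 4. ∎

## 7. Proofs of the corollaries

Set $y=0$ and restrict to the paths, which have components only in degrees at least $1$. Then the operators $\mathsf M^{\pm1}$ and $\mathbb U^{\pm1}$ do not decrease total degree. So $\mathsf R_0^{\pm1}$ preserve the degree filtrations. By (9), so do $d\Upsilon$ and its inverse. Passing to associated graded rings gives graded ring isomorphisms
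$$\phi_r:(H_{\mathcal X},\star_{\theta^1_{\mathcal X}(r)})\longrightarrow(H_Y,\star_{\theta^1_Y(r)}),\tag{10}$$
where the superscript denotes the part of degree one. In particular, $H_{\mathcal X}$ and $H_Y$ have the same Betti numbers.

**Proof of Corollary 2.** When $X$ is the coarse space, only the class $\beta=0$ contributes to the left side of (10). That product therefore depends only on $\theta^{\rm tw}_{\mathcal X}(r)$, and is holomorphic near $\theta^{\rm tw}=0$. Since $\vartheta_-=s+O(w)$, this parameter tends to $0$ as $r\to0$. The product at $0$ is the Chen–Ruan product. Take $\theta(r)=\theta_Y^1(r)$. ∎

**Proof of Corollary 3.** We follow the argument of [CIT, §5]. The map $U_0=\mathbb U|_{z=1}$ commutes with $\omega$, so each $\omega^j$ has the same total rank on $H_{\mathcal X}$ and $H_Y$. On $H_{\mathcal X}$ it has maximal rank in every degree, by hypothesis. Since the Betti numbers agree, the same is true on $H_Y$.

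On both sides the degree filtration is therefore the weight filtration of the nilpotent operator $\omega$. So $U_0$ preserves it, and
$$\mathbb U=\mathsf L+\mathbb U_1z^{-1}+\cdots$$
with $\mathsf L$ invertible. By part 4 of the theorem, $\mathsf L$ is a graded $H^*(X)$-linear isometry with $\mathsf L1=1$.

Uniqueness of Birkhoff factorization in (1) gives $\mathsf R=\mathsf L$. It also gives $\Upsilon(\sigma)=c+\mathsf L\sigma$, where $c=\mathbb U_1(1)\in H^2(Y;\mathbb C)$. Equation (9) is now the required identity of products.

The formula $\mathsf M_Y(c+\mathsf L\sigma)=\mathbb U\mathsf M_{\mathcal X}(\sigma)\mathsf L^{-1}$ continues $\mathsf M_Y$ wherever $\mathsf M_{\mathcal X}$ continues. Suppose that $X$ is the coarse space. Each basic series of $\mathcal X$ is then a finite sum of exponentials $e^{\theta'\cdot\beta}$ times series in $\theta^{\rm tw}$. Its continuation depends only on the path of $\theta^{\rm tw}$, which ends at $0$. We can therefore continue to $\sigma=0$. Setting $y=0$ gives the last assertion. ∎

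**Proof of Corollary 4.** The resolution is an isomorphism over the smooth locus of $X$, whose complement in $\mathcal X$ has codimension at least two. So the symplectic form extends to a symplectic form on $\mathcal X$. The eigenvalues of each isotropy element then occur in inverse pairs. Hence $\mathrm{age}(g)=\mathrm{age}(g^{-1})$, and Corollary 3 applies. All Gromov–Witten invariants of $Y$ with $\beta\ne0$ vanish [KL], so $\star_c$ is the cup product. ∎
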